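\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\bL}{\mathbf L}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\negl}{O(N^{-\infty})}

\title{A fractal Weyl law for open quantum baker's maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two results on the eigenvalues of open quantum baker's maps in large base. First, we establish the fractal Weyl law for alphabets with comparably spaced letters: the number of eigenvalues outside a small disk is bounded above and below by multiples of $N^\delta$, for every large matrix size $N$. Secondly, for alphabets whose dimensions $\delta$ are dense in $(0,1)$ and for a set of $N$ of positive density, we count the leading eigenvalues exactly and place them in a thin annulus. As an application, the spectral gap exponent $\frac12-\frac\delta2$ cannot be improved in the limit of large base.
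\end{abstract}

\maketitle

\section{Introduction}

The fractal Weyl law predicts that the number of long-lived resonances of a chaotic scattering system grows like a power of the frequency, with exponent determined by the dimension of the trapped set. Upper bounds of this form go back to Sj\"ostrand~\cite{S90} and are known in wide generality, see Guillop\'e--Lin--Zworski~\cite{GLZ04} and Nonnenmacher--Sj\"ostrand--Zworski~\cite{NSZ14}. That they are sharp was conjectured by Lu--Sridhar--Zworski~\cite{LSZ03}. Here we prove the matching lower bound for a class of open quantum baker's maps.

Fix a base $M$, an alphabet $\mathcal A\subset\{0,\dots,M-1\}$, and a cutoff $\chi\in C^\infty_{\mathrm c}((0,1);[0,1])$. For $N$ a multiple of $M$, the map is the $N\times N$ matrix
\begin{equation}\label{e:BN}
B_N=\mathcal F_N^*\,\diag\big(\chi_{N/M}\mathcal F_{N/M}\chi_{N/M},\dots,\chi_{N/M}\mathcal F_{N/M}\chi_{N/M}\big)\,I_{\mathcal A,M}.
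\end{equation}
Here $\mathcal F_N=N^{-1/2}(e^{-2\pi ijl/N})_{0\le j,l<N}$, the matrix $\chi_{N/M}$ is diagonal with entries $\chi(jM/N)$, and $I_{\mathcal A,M}$ projects onto the coordinates $j$ with $\lfloor jM/N\rfloor\in\mathcal A$. Put
$$
m=|\mathcal A|,\qquad \delta=\frac{\log m}{\log M},\qquad I=\bigcup_{a\in\mathcal A}\Big[\frac aM,\frac{a+1}M\Big].
$$
The number $\delta$ is the dimension of the Cantor set with base $M$ digits in $\mathcal A$. We always assume that
\begin{equation}\label{e:standing}
m\ge2,\qquad \mathcal A\subset\{1,\dots,M-2\},\qquad \chi=1\text{ near }I,
\end{equation}
so that the cutoff does not damp the trapped set. Counting with algebraic multiplicity, let
$$
\mathcal N_N(r)=\#\{\lambda\in\Sp(B_N):|\lambda|\ge r\}.
$$
In this model the fractal Weyl law, studied by Nonnenmacher--Zworski~\cite{NZ05,NZ07}, says that $\mathcal N_N(r)$ has order $N^\delta$ for small fixed $r>0$. The following is known about the spectrum:
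\begin{itemize}
\item Dyatlov--Jin~\cite{DJ17} bounded the spectral radius for $N=M^k$ using a fractal uncertainty principle. For consecutive digits, $\delta\le\frac12$, large $M$, and most $N$, Kangabire~\cite[Theorem~3]{K24} obtained the bound $M^{-(\frac12-\frac\delta2)+\epsilon}$.
\item The bound $\mathcal N_N(r)=O(N^{\delta+\epsilon})$ of~\cite{DJ17} was improved to $O(N^\delta)$ by Li~\cite{L22}. For $r$ close to the spectral gap there are smaller exponents, see~\cite{DJ17} and Cunningham~\cite{C26}.
\item A lower bound of order $N^\delta$ was proved in~\cite{NZ07} for a different, explicitly solvable model, in which $\mathcal F_N$ is replaced by the Walsh transform. For the maps~\eqref{e:BN} there is numerical evidence~\cite{NZ05,DJ17}.
\end{itemize}

This leaves open the lower bound for the maps~\eqref{e:BN}. The difficulty is that $B_N$ is far from normal, so having many large singular values does not force it to have any large eigenvalues. The same problem is open for convex co-compact hyperbolic surfaces, see Jakobson--Naud~\cite{JN12} for lower bounds and Soares~\cite{So26} for recent upper bounds.

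Our first result is the fractal Weyl law for all $N$. We say that $\mathcal A$ is \emph{$\Lambda$-spaced} if $|a-a'|\ge\Lambda^{-1}\diam\mathcal A$ for all distinct $a,a'\in\mathcal A$. Every alphabet with two letters is $1$-spaced, and every arithmetic progression is $(m-1)$-spaced.

\begin{theo}\label{t:weyl}
For each $\Lambda\ge1$ there exist $M_0,C_0$ such that the following holds. Assume that $M\ge M_0$, that~\eqref{e:standing} holds, and that $\mathcal A$ is $\Lambda$-spaced. Then for each $0<r\le M^{-C_0}$ there exists $C$ such that
\begin{equation}\label{e:weyl}
C^{-1}N^\delta\ \le\ \mathcal N_N(r)\ \le\ CN^\delta
\end{equation}
for all sufficiently large $N\in M\mathbb N$.
\end{theo}

There is no arithmetic or genericity condition on $N$, and no perturbation of the map. The proof gives an exact count: for each large $N$ there is a radius $r(N)\ge M^{-C_0}$ at which $\mathcal N_N(r(N))=dm^{k+1}$, where $d$ is a bounded positive integer and $M^k$ is comparable to $N$.

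Since $m\le\Lambda+1$ and $M$ is large, the dimension in Theorem~\ref{t:weyl} is small. Our second result allows $\delta$ arbitrarily close to $1$, at the price of restricting $N$.

\begin{theo}\label{t:band}
Assume~\eqref{e:standing} and let $\mathcal A=a_0+\ell S$, where $\ell\in\mathbb N$ and $S\subset\mathbb Z$ contains exactly one element of each residue class modulo $m$. Suppose that
$$
\varepsilon:=\frac{\diam S}{\sqrt{mM}}\le\frac1{20}.
$$
Let $N\in M\mathbb N$ be sufficiently large and satisfy, for some $k\in\mathbb N$,
\begin{equation}\label{e:goodN}
\Big|\frac{m\ell^2N}{M^{k+1}}-1\Big|\le\frac1{\varepsilon M}.
\end{equation}
Then $B_N$ has exactly $m^k$ eigenvalues in the annulus
$$
(1-8\varepsilon)\sqrt{m/M}<|\lambda|<(1+8\varepsilon)\sqrt{m/M},
$$
and all its other eigenvalues satisfy $|\lambda|<8\varepsilon\sqrt{m/M}$.
\end{theo}

The values of $N$ allowed by~\eqref{e:goodN} have positive lower density, and for them $m^k$ is comparable to $N^\delta$. The theorem applies to any $m$ consecutive digits once $M\ge400m$. It also shows that $\mathcal N_N(r)/N^\delta$ need not converge: for $r=\frac12\sqrt{m/M}$ the count is constant on each of the intervals~\eqref{e:goodN}, while $N^\delta$ changes by a fixed factor.

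As an application, take $\mathcal A=\{1,\dots,m\}$ with $M\ge400m$. Up to a shift by one, these include the alphabets of~\cite[Theorem~3]{K24} in large base. Since $\varepsilon\le\sqrt{m/M}$, for a set of $N$ of positive lower density we get
$$
\max\{|\lambda|:\lambda\in\Sp(B_N)\}\ \ge\ \big(1-8M^{-(\frac12-\frac\delta2)}\big)\,M^{-(\frac12-\frac\delta2)}.
$$
Thus for fixed $\delta$ and $M\to\infty$, no gap with exponent larger than $\frac12-\frac\delta2$ can hold for almost all $N$.

We do not prove the fractal Weyl law for every pair $(M,\mathcal A)$. In particular small bases remain open, and our $M_0$ is not explicit.

Both proofs replace $B_N$ by a transfer operator acting on holomorphic functions near the pieces of size about $1/N$ of the Cantor set. Such spaces were used for upper bounds in~\cite{GLZ04}. We keep finitely many Taylor coefficients on each piece and show that the resulting operator dominates the remainder, so that a whole circle is free of spectrum. Finite rank approximations under strong contraction appear, in a different asymptotic regime, in Weich's work on resonance chains~\cite{W15}. What allows $N\to\infty$ here is that our estimates are uniform in the oscillating phases attached to the pieces. They only require that an interpolation problem for exponential polynomials be solvable. For some $N$ it is not, and we then raise the number of Taylor coefficients. The Harish-Chandra--Itzykson--Zuber formula shows that this always restores solvability.

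\section{Preliminaries}

In this section constants may depend on $M,\mathcal A,\chi$, but not on $N$. Put $e(x)=e^{2\pi ix}$ and $\gamma_a(x)=(x+a)/M$, and define
\begin{equation}\label{e:transfer}
\mathcal Lf(x)=M^{-1/2}\sum_{a\in\mathcal A}e(Nax/M)f(\gamma_a(x)).
\end{equation}
This operator sends $e(N\xi x)$ to a combination of the functions $e(N\gamma_a(\xi)x)$. For a word $\ba=a_1\dots a_j$ put $\gamma_\ba=\gamma_{a_1}\circ\dots\circ\gamma_{a_j}$. By induction, for $j\ge1$,
\begin{equation}\label{e:iterate}
\mathcal L^jf(x)=M^{-j/2}\sum_{\ba\in\mathcal A^j}e(N\xi_\ba x+\psi_\ba)f(\gamma_\ba(x)),\qquad \xi_\ba\in I,\quad \psi_\ba\in\mathbb R.
\end{equation}

For a function $f$ on $[0,1]$, let $[f]\in\mathbb C^N$ have entries $\chi(j/N)f(j/N)$. For $u\in\mathbb C^N$, define the trigonometric polynomial
$$
Tu(x)=N^{-1/2}\sum_{l=0}^{N-1}(\mathcal F_NB_Nu)(l)\,e(lx).
$$
Then $Tu(j/N)=(B_Nu)(j)$, and only frequencies with $l/N\in I$ occur in $Tu$. Note that $\|B_N\|\le1$ and that $B_N$ only reads the entries with $j/N\in I$. Let $\mathcal U=\{x\in\mathbb C:\dist(x,[0,1])<1\}$.

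\begin{lemm}\label{l:wkb}
Let $f(x)=e(N\xi x)g(x)$, where $\xi\in I$ and $g$ is holomorphic on $\mathcal U$ with $|g|\le1$. Then, uniformly in $\xi$ and $g$,
$$
B_N[f]=[\mathcal Lf]+\negl.
$$
Moreover, for each fixed $C$ we have $T[f](x)=\mathcal Lf(x)+\negl$ for all $x\in\mathbb C$ with $\dist(x,I)\le C/N$.
\end{lemm}

\begin{proof}
Put $N'=N/M$. For $a\in\mathcal A$ and $x\in[0,1]$ let
$$
h_a(x)=\chi(x)f(\gamma_a(x))=e(N'\xi x)g_a(x),\qquad g_a=e(N'\xi a)\,\chi\cdot(g\circ\gamma_a).
$$
The function $g_a$ is bounded in $C^\infty_{\mathrm c}((0,1))$. Hence the Fourier coefficients of $h_a$ satisfy $\hat h_a(l)=O((1+|l-N'\xi|)^{-\infty})$. The $a$-th block of $[f]$, multiplied by $\chi_{N'}$, consists of the samples $h_a(j/N')$. Therefore
$$
T[f](x)=M^{-1/2}\sum_{a\in\mathcal A}e(aN'x)\sum_{l=0}^{N'-1}\chi(l/N')\sum_{p\in\mathbb Z}\hat h_a(l+pN')\,e(lx).
$$
Fix $c>0$ such that $\chi=1$ on $I+[-c,c]$. The terms with $p\ne0$ or $|l-N'\xi|>cN'$ are negligible. So for $|\operatorname{Im}x|\le C/N$,
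$$
T[f](x)=M^{-1/2}\sum_{a\in\mathcal A}e((a+\xi)N'x)s_a(x)+\negl,
$$
where $s_a(x)=\sum_{|l-N'\xi|\le cN'}\hat h_a(l)e((l-N'\xi)x)$. On $[0,1]$ we have $s_a=g_a+\negl$ with all derivatives. This gives the first claim.

Each derivative of $s_a$ is bounded in the strip $|\operatorname{Im}x|\le C/N$. Near a point $x_0\in I$ the function $g_a$ equals the holomorphic function $e(N'\xi a)\,g\circ\gamma_a$. Taylor's formula at $x_0$, to any order, shows that $s_a$ agrees with this function up to $\negl$ when $|x-x_0|\le C/N$. This gives the second claim.
\end{proof}

We now introduce the operator whose spectrum we will study. Write $\mathcal A=a_*+\ell A$, where $a_*\in\mathbb R$, $\ell>0$, and $A\subset\mathbb R$ are independent of $N$. Choose $k\in\mathbb N$ and $R$, depending on $N$, such that
\begin{equation}\label{e:admissible}
C^{-1}\le NM^{-k}\le C,\qquad 1\le R\le C,\qquad \max_{\alpha\in A}|\alpha|+\frac RM\le\frac R2.
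\end{equation}
Let $H_R$ be the Hardy space of the disk $\{|y|<R\}$, with norm
$$
\Big\|\sum_{j\ge0}c_jy^j\Big\|_R^2=\sum_{j\ge0}|c_j|^2R^{2j},
$$
and let $\mathcal H=\bigoplus_{v\in A^k}H_R$. We also write $\|\cdot\|_R$ for the norm on orthogonal sums of copies of $H_R$. For a word $v=v_1\dots v_k$ put $v'=v_1\dots v_{k-1}$. Define the compact operator $\bL$ on $\mathcal H$ by
\begin{equation}\label{e:bL}
(\bL F)_v(y)=\sum_{\alpha\in A}\omega_{\alpha v}\,e^{i\theta\alpha y}F_{\alpha v'}\Big(v_k+\frac yM\Big),\qquad \theta=\frac{2\pi N\ell^2}{M^{k+2}}.
\end{equation}
Here, with $x_*=a_*/(M-1)$,
\begin{equation}\label{e:omega}
\omega_{\alpha v}=c_\alpha\exp\Big(i\theta\alpha\sum_{j=1}^kv_jM^{k+1-j}\Big),\qquad c_\alpha=e\Big(\frac{Nx_*(a_*+2\ell\alpha)}M\Big).
\end{equation}
Note that $|\omega_{\alpha v}|=1$.

\begin{lemm}\label{l:intertwine}
Assume~\eqref{e:admissible} and put $L=M^{-1/2}\bL$. There exist an integer $p=k+O(1)$ and operators $E:\mathcal H\to\mathbb C^N$, $W:\mathbb C^N\to\mathcal H$ of norm $O(N^C)$ such that, in operator norm,
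\begin{equation}\label{e:intertwine}
B_NE=EL+\negl,\quad WE=L^p+\negl,\quad EW=B_N^p+\negl.
\end{equation}
\end{lemm}

\begin{proof}
Put $\varphi(y)=x_*+\ell y/M$ and $\Omega=\varphi(\{|y|<R\})$. For $a=a_*+\ell\alpha$ and $x=\varphi(y)$, a computation gives
$$
\gamma_a(x)=\varphi(\alpha+y/M),\qquad
e(Nax/M)\,e(Nx_*\gamma_a(x))=e(Nx_*x)\,c_\alpha\,e^{i\theta M^k\alpha y}.
$$
If $\ba\in\mathcal A^k$ corresponds to $v\in A^k$, then $\gamma_\ba(\varphi(y))=\varphi(\sum_jv_jM^{1-j}+M^{-k}y)$. Identify $F\in\mathcal H$ with the family $f=(f_\ba)$ of functions on $\Omega$ given by
$$
f_\ba(\varphi(y))=e\big(Nx_*\gamma_\ba(\varphi(y))\big)F_v(y).
$$
The sets $\gamma_\ba(\Omega)$ lie within $C/N$ of $I$, so the exponential factor and its inverse are bounded. By the formulas above, $L$ becomes
$$
(Lf)_\ba(x)=M^{-1/2}\sum_{b\in\mathcal A}e(Nb\gamma_\ba(x)/M)\,f_{ba_1\dots a_{k-1}}(\gamma_{a_k}(x)).
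$$

For a holomorphic function $g$ put $Jg=(g\circ\gamma_\ba)_\ba$, so that $LJ=J\mathcal L$. With the notation of~\eqref{e:iterate}, put
$$
Kf(x)=M^{-k/2}\sum_{\ba\in\mathcal A^k}e(N\xi_\ba x+\psi_\ba)f_\ba(x),\qquad x\in\Omega.
$$
Then $KJ=\mathcal L^k$, and iterating the formula for $L$ gives $JK=L^k$. It follows that $JKL=LJK=J\mathcal LK$. As $J$ is injective on holomorphic functions on $\Omega$, we get $KL=\mathcal LK$.

By~\eqref{e:admissible}, the Cantor set lies in $\varphi(\{|y|\le R/2\})$. So there is $k_0\ge1$, independent of $N$, such that $\gamma_\bb(\mathcal U)\subset\varphi(\{|y|<3R/4\})$ for all $\bb\in\mathcal A^{k_0}$. Then $\mathcal L^{k_0}Kf$ is a sum of $m^{k+k_0}=O(N^C)$ functions of the type in Lemma~\ref{l:wkb}, with coefficients $O(\|F\|_R)$. Define
$$
Ef=[\mathcal L^{k_0}Kf],\qquad W=JT,\qquad p=k+k_0+1.
$$
Both operators have polynomially bounded norms. Lemma~\ref{l:wkb} gives, modulo $\negl\|F\|_R$,
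$$
B_NEf=[\mathcal L^{k_0+1}Kf]=ELf,\qquad WEf=J\mathcal L^{k_0+1}Kf=L^pf.
$$

Finally, $EWu=[\mathcal L^{p-1}Tu]$. The vectors $B_Nu$ and $[Tu]$ have the same entries for $j/N\in I$, so $B_N^2u=B_N[Tu]$. For $j\le p$, the function $\mathcal L^jTu$ is a sum of $O(N^C)$ exponentials $e(N\xi x)$ with $\xi\in I$ and coefficients $O(\|u\|)$. Applying Lemma~\ref{l:wkb} $p-1$ times and using $\|B_N\|\le1$, we obtain $B_N^pu=[\mathcal L^{p-1}Tu]+\negl\|u\|$.
\end{proof}

Individual eigenvalues may be unstable under errors as small as those in~\eqref{e:intertwine}. However, we can transfer the number of eigenvalues outside a circle on which the resolvent is controlled.

\begin{prop}\label{p:count}
Assume~\eqref{e:admissible}, and let $C^{-1}\le\rho\le C$. Suppose that $\|(z-\bL)^{-1}\|\le N^C$ for $|z|=\rho$, and that $\bL$ has exactly $Q\le N^C$ eigenvalues in $\{|z|>\rho\}$. Then for large $N$ the matrix $B_N$ has no eigenvalue of modulus $M^{-1/2}\rho$, and exactly $Q$ eigenvalues of larger modulus.
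\end{prop}

\begin{proof}
On the circle $|z|=M^{-1/2}\rho$ define
$$
G(z)=\sum_{j=0}^{p-1}z^{-j-1}B_N^j+z^{-p}E(z-L)^{-1}W.
$$
Since $p=O(\log N)$, this is polynomially bounded. By~\eqref{e:intertwine},
$$
(z-B_N)G(z)=1-z^{-p}B_N^p+z^{-p}EW+\negl=1+\negl.
$$
Thus $z-B_N$ is invertible, with inverse $G(z)+\negl$.

Let $\Pi$ and $\Pi_N$ be the spectral projectors of $L$ and $B_N$ for the exterior of the circle, and put
$$
Y=-\frac1{2\pi i}\oint z^{-p}(z-L)^{-1}\,dz.
$$
Then $Y$ equals $L^{-p}$ on the range of $\Pi$ and vanishes on its kernel. So $Y$ has rank $Q$, its norm is polynomially bounded, and $YL^p=\Pi$. Integrating $G$ over the circle gives $\Pi_N=EYW+\negl$. Hence
$$
\tr\Pi_N=\tr(YWE)+\negl=\tr(YL^p)+\negl=Q+\negl.
$$
Both $\tr\Pi_N$ and $Q$ are integers, so they are equal for large $N$.
\end{proof}

To verify the hypothesis we will use the following standard fact. Suppose that $\bL_0$ is compact and that on the circle $|z|=\rho$ its resolvent exists and satisfies
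\begin{equation}\label{e:neumann}
\|(\bL-\bL_0)(z-\bL_0)^{-1}\|\le\kappa<1.
\end{equation}
By the Neumann series, this circle lies in the resolvent set of $\bL_0+t(\bL-\bL_0)$ for all $t\in[0,1]$. So $\bL$ and $\bL_0$ have equally many eigenvalues outside it, and on it $\|(z-\bL)^{-1}\|\le(1-\kappa)^{-1}\|(z-\bL_0)^{-1}\|$.

The upper bound in~\eqref{e:weyl} is due to Li~\cite{L22}. We include a short proof under our assumptions.

\begin{lemm}\label{l:upper}
For each $r>0$ we have $\mathcal N_N(r)=O(N^\delta)$.
\end{lemm}

\begin{proof}
Choose any $k,R$ satisfying~\eqref{e:admissible}, and denote singular values by $s_i$. The operator $L$ is the restriction from $H_R$ to $H_{3R/4}$ in each component, followed by a uniformly bounded operator. Thus $s_i(L)\le C(3/4)^{i/m^k}$. Fix $\tau>0$ and let $q=C_\tau m^k$ with $C_\tau$ a large integer. Horn's inequality gives
$$
s_q(L^p)^q\le\prod_{i\le q}s_i(L)^p\le\tau^{pq}.
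$$
By~\eqref{e:intertwine} we have $B_N^{2p}=EL^pW+\negl$. Since $p$ is comparable to $\log N$, for small $\tau$ and large $N$ we get $s_q(B_N^{2p})<r^{4p}$. Order the eigenvalues $\lambda_i$ of $B_N$ by decreasing modulus. Weyl's inequality and $\|B_N\|\le1$ give
$$
|\lambda_{2q}|^{4pq}\le\prod_{i\le2q}s_i(B_N^{2p})<r^{4pq}.
$$
Hence $\mathcal N_N(r)<2q=O(N^\delta)$.
\end{proof}

\section{The fractal Weyl law for all matrix sizes}

In this section we prove Theorem~\ref{t:weyl}. Fix $m$ and $\Lambda$. Let $\mathfrak A$ be the compact family of $m$-element subsets of $[0,1]$ whose points are at least $1/\Lambda$ apart. For $A\in\mathfrak A$, $\theta\ge0$, and $d\in\mathbb N$, let $\mathcal E_\theta$ be the $md$-dimensional space of solutions of
$$
\prod_{\alpha\in A}(\partial_y-i\theta\alpha)^df=0.
$$
For $\theta>0$ it is spanned by the functions $y^je^{i\theta\alpha y}$ with $j<d$ and $\alpha\in A$. For $\theta=0$ it consists of the polynomials of degree less than $md$.

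We call the pair $(A,\theta)$ \emph{$d$-normal} if no nonzero $f\in\mathcal E_\theta$ vanishes to order at least $d$ at every point of $A$. Solutions with given initial data depend continuously on $(A,\theta)$, so this is an open condition. It always holds for $\theta=0$. It can fail for $\theta>0$: the pair $(\{0,1\},2\pi)$ is not $1$-normal.

\begin{lemm}\label{l:normal}
For each $\Theta>0$ there exists $d$ such that every pair in $\mathfrak A\times[0,\Theta]$ is $d$-normal.
\end{lemm}

\begin{proof}
Put $n=md$, and let $x_1,\dots,x_n$ list the points of $A$, each repeated $d$ times. Let $\Delta(\theta)$ be the determinant of the $n\times n$ matrix whose $(j,l)$ entry is the divided difference of $e^{i\theta xy}$ at $x_1,\dots,x_j$ in $x$ and at $x_1,\dots,x_l$ in $y$. For $\theta>0$, the divided differences in $x$ form a basis of $\mathcal E_\theta$. Those in $y$ span the same space of functionals as $f\mapsto f^{(j)}(b)$, $j<d$, $b\in A$. So $(A,\theta)$ is $d$-normal if and only if $\Delta(\theta)\ne0$.

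If the $x_j$ were distinct, $\Delta(\theta)$ would equal $\det(e^{i\theta x_jx_l})/\prod_{j<l}(x_l-x_j)^2$. The Harish-Chandra--Itzykson--Zuber formula~\cite{HC57,IZ80} then reads
$$
\Delta(\theta)=\frac{(i\theta)^{n(n-1)/2}}{1!\,2!\cdots(n-1)!}\int_{\mathrm U(n)}e^{i\theta\tr(XUXU^*)}\,dU,\qquad X=\diag(x_1,\dots,x_n),
$$
where $dU$ is the Haar probability measure. By continuity this holds for repeated points too. Subtracting from $X$ its mean eigenvalue multiplies the integral by a unimodular number. So we may assume that $\tr X=0$ and $\|X\|\le1$. We must show that, for large $d$,
$$
\phi(\theta)=\mathbb E\,e^{i\theta w},\qquad w=\tr(XZ),\quad Z=UXU^*,
$$
has no zeros on $[0,\Theta]$.

We show that $w$ is asymptotically Gaussian by the eigenfunction method of Meckes~\cite{M09}. Let $(H_\nu)$ be an orthonormal basis of the Hermitian matrices for the Hilbert--Schmidt product. Let $\partial_\nu$ be the derivative along $U\mapsto e^{isH_\nu}U$, so that $\partial_\nu w=i\tr(X[H_\nu,Z])$. Since $\tr Z=0$, we have $\sum_\nu[H_\nu,[H_\nu,Z]]=2nZ$. Therefore
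$$
\sum_\nu\partial_\nu^2w=-2nw,\qquad
\sum_\nu(\partial_\nu w)^2=\|[X,Z]\|_{\mathrm{HS}}^2=2n\Gamma,
$$
where $\Gamma=\frac1n\tr(X^2Z^2)-\frac1n\tr(XZXZ)$. Integration by parts gives $\mathbb E(we^{i\theta w})=i\theta\,\mathbb E(\Gamma e^{i\theta w})$, that is,
\begin{equation}\label{e:stein}
\phi'(\theta)=-\theta\,\mathbb E(\Gamma e^{i\theta w}).
\end{equation}

Now let $d\to\infty$ along a sequence for which the sets $A$ converge in $\mathfrak A$. Let $s$ be the variance of the uniform distribution on the limit set. We use Voiculescu's theorem~\cite{V91}, see~\cite[Theorem~5.4.10]{AGZ10}: if $X$ is deterministic and bounded with convergent spectral distribution, then normalized traces of polynomials in $X$ and $UXU^*$ converge in probability to their values for a free pair. For a centered free pair, the two terms in $\Gamma$ are $s^2$ and $0$. As $|\Gamma|\le2$, we get $\mathbb E|\Gamma-s^2|\to0$.

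By~\eqref{e:stein}, $\phi'(\theta)=-s^2\theta\phi(\theta)+o(1)$ uniformly on $[0,\Theta]$. Hence $\phi(\theta)\to e^{-s^2\theta^2/2}$ uniformly there. The limit has no zeros, and the lemma follows by compactness of $\mathfrak A$.
\end{proof}

The next proposition is the main estimate. For small $\theta$ the operator $\bL$ is very badly conditioned, and its norm is of no use. We instead compare the error term with the main term on each vector.

\begin{prop}\label{p:main}
Suppose that every pair in $\mathfrak A\times[0,\Theta]$ is $d$-normal. There exist $C,c>0$, depending only on $m,\Lambda,d,\Theta$, with the following property. Let $A\in\mathfrak A$ and
$$
\frac CM\le\theta\le\Theta,\qquad R=\frac{4\Theta}\theta,\qquad \sigma=\frac RM,\qquad \rho=c\,\sigma^{d-1}R^{1-md}.
$$
Then $4\le R\le M/4$. For every $k\ge1$ and every choice of unimodular numbers $\omega_{\alpha v}$, the operator~\eqref{e:bL} has exactly $dm^{k+1}$ eigenvalues in $\{|z|>\rho\}$, and $\|(z-\bL)^{-1}\|\le C/\rho$ for $|z|=\rho$.
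\end{prop}

\begin{proof}
All constants below depend only on $m,\Lambda,d,\Theta$. Since $\sigma=4\Theta/(M\theta)$, we may assume that $\sigma$ is as small as we wish, and in particular $\sigma\le\frac14$. The substitution $\zeta=\theta y$ identifies $H_R$ isometrically with $H_{4\Theta}$, and $\mathcal E_\theta$ with $\mathcal E_1$. We write $\|\cdot\|_2$ for the Hardy norm on the disk of radius~$2$.

\smallskip
\noindent\emph{Step 1: a splitting.} Let $\mathcal K\subset H_R$ consist of the functions vanishing to order at least $d$ on $A$. We claim that
\begin{equation}\label{e:split}
H_R=\mathcal E_\theta\oplus\mathcal K,\quad\text{with projections of norm at most }C.
\end{equation}
In the variable $\zeta$, the space $\mathcal K$ is the common kernel of the functionals
$$
f\longmapsto\oint_{|\zeta|=2\Theta}\frac{\zeta^jf(\zeta)}{\prod_{b\in A}(\zeta-\theta b)^d}\,d\zeta,\qquad 0\le j<md.
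$$
These are bounded on $H_{4\Theta}$ and continuous in $(A,\theta)\in\mathfrak A\times[0,\Theta]$. Together they are injective on $\mathcal E_1$. For $\theta>0$ this is normality, and for $\theta=0$ it is uniqueness for the initial value problem. Compactness gives~\eqref{e:split}.

We next record three scalar estimates:
\begin{align}
\|f\|_2^2&\le C\sum_{b\in A}\sum_{j<d}|f^{(j)}(b)|^2,&& f\in\mathcal E_\theta,\label{e:E1}\\
\|f\|_R&\le CR^{md-1}\|f\|_2,&& f\in\mathcal E_\theta,\label{e:E2}\\
\|f\|_2&\le CR^{-md}\|f\|_R,&& f\in\mathcal K.\label{e:K}
\end{align}
The first follows from normality and compactness of $\mathfrak A\times[0,\Theta]$. For the second, the norm of $H_{4\Theta}$ on $\mathcal E_1$ is controlled by the first $md$ Taylor coefficients in $\zeta$ at the origin. These are $\theta^{-j}f^{(j)}(0)/j!$, and they are bounded by $CR^j\|f\|_2$. For the third, write $f=h\prod_{b\in A}(y-b)^d$. The polynomial has modulus at least $(3R/4)^{md}$ on $|y|=R$ and at most $3^{md}$ on $|y|=2$, and $\|h\|_2\le\|h\|_R$.

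\smallskip
\noindent\emph{Step 2: the main term.} Factor $\bL=\mathbf S\mathbf Z$, where
$$
(\mathbf ZF)_{wb}(y)=F_w\Big(b+\frac yM\Big),\qquad
(\mathbf SG)_v(y)=\sum_{\alpha\in A}\omega_{\alpha v}e^{i\theta\alpha y}G_{\alpha v}(y).
$$
Here $v,w\in A^k$, $b\in A$, and $G$ is indexed by words of length $k+1$. Let $\mathbf P$ truncate each component to its Taylor polynomial of degree less than $d$, and put
$$
\bL_0=\mathbf S\mathbf P\mathbf Z,\qquad
\mathbf E=\bigoplus_{v\in A^k}\mathcal E_\theta,\qquad
\mathbf K=\bigoplus_{v\in A^k}\mathcal K.
$$
Then $\bL_0$ takes values in $\mathbf E$ and vanishes on $\mathbf K$.

Each component of $G$ enters exactly one component of $\mathbf SG$. In the variable $\zeta$, the functions $\zeta^je^{i\alpha\zeta}$ are linearly independent, uniformly in $A\in\mathfrak A$. Therefore, whatever the phases $\omega_{\alpha v}$,
\begin{equation}\label{e:S}
\|\mathbf SG\|_R\le C\|G\|_R,\qquad \|\mathbf S\mathbf PG\|_R\ge C^{-1}\|\mathbf PG\|_R.
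\end{equation}
For a scalar function $f$ and $b\in A$ we have
\begin{equation}\label{e:zoom}
\|f(b+\cdot/M)\|_R^2=\sum_{j\ge0}\Big|\frac{f^{(j)}(b)}{j!}\Big|^2\sigma^{2j},\qquad
\Big|\frac{f^{(j)}(b)}{j!}\Big|\le C2^j\|f\|_2,
\end{equation}
where the inequality is Cauchy's estimate on the disk of radius $\frac12$ around $b$. Keep the terms $j<d$ in~\eqref{e:zoom} and use~\eqref{e:S}, \eqref{e:E1}, and~\eqref{e:E2}. For a suitable $c$ in the definition of $\rho$, we get
\begin{equation}\label{e:lower}
\|\bL_0F\|_R\ge C^{-1}\sigma^{d-1}\|F\|_2\ge2\rho\|F\|_R,\qquad F\in\mathbf E.
\end{equation}
Thus $\bL_0$ has exactly $\dim\mathbf E=dm^{k+1}$ eigenvalues in $\{|z|>\rho\}$. Moreover, for $|z|=\rho$ and $F\in\mathbf E$,
\begin{equation}\label{e:resE}
\|(z-\bL_0)^{-1}F\|_R\le\rho^{-1}\|F\|_R,\qquad \|\bL_0(z-\bL_0)^{-1}F\|_R\le2\|F\|_R.
\end{equation}
On $\mathbf K$ the resolvent is multiplication by $z^{-1}$.

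\smallskip
\noindent\emph{Step 3: the remainder.} The terms $j\ge d$ in~\eqref{e:zoom}, together with~\eqref{e:S}, give
$$
\|(\bL-\bL_0)F\|_R\le C\sigma^d\|F\|_2,\qquad F\in\mathcal H.
$$
By~\eqref{e:lower} and~\eqref{e:K}, it follows that
\begin{align*}
\|(\bL-\bL_0)F\|_R&\le C\sigma\|\bL_0F\|_R,&&F\in\mathbf E,\\
\|(\bL-\bL_0)F\|_R&\le C\sigma^dR^{-md}\|F\|_R\le C\sigma\rho\|F\|_R,&&F\in\mathbf K.
\end{align*}
Combining these bounds with~\eqref{e:resE} and~\eqref{e:split}, we obtain for $|z|=\rho$
$$
\|(z-\bL_0)^{-1}\|\le C/\rho,\qquad \|(\bL-\bL_0)(z-\bL_0)^{-1}\|\le C\sigma.
$$
For small $\sigma$ this is~\eqref{e:neumann} with $\kappa=\frac12$, which finishes the proof.
\end{proof}

Increasing $k$ by one divides $\theta$ by $M$. To treat all $N$ we must therefore cover an interval of values of $\theta$ whose endpoints have ratio $M$. This takes two applications of Proposition~\ref{p:main}.

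\begin{proof}[Proof of Theorem~\ref{t:weyl}]
The upper bound is Lemma~\ref{l:upper}. Since $m\le\Lambda+1$, we may fix $m$. Take $a_*=\min\mathcal A$ and $\ell=\diam\mathcal A$, so that $A\in\mathfrak A$.

By openness and compactness, there is $\Theta_1\in(0,1]$ such that every pair in $\mathfrak A\times[0,\Theta_1]$ is $1$-normal. Let $C_1\ge1$ be the constant of Proposition~\ref{p:main} for $d=1$ and $\Theta=\Theta_1$. By Lemma~\ref{l:normal}, there is $d_2$ such that every pair in $\mathfrak A\times[0,C_1]$ is $d_2$-normal. Let $C_2$ be the constant of Proposition~\ref{p:main} for $d=d_2$ and $\Theta=C_1$. Take $M_0\ge C_2/\Theta_1$.

Given $M\ge M_0$ and a large $N$, choose $k$ such that
$$
\frac{C_1}M\le\theta=\frac{2\pi N\ell^2}{M^{k+2}}<C_1.
$$
If $\theta\le\Theta_1$, then Proposition~\ref{p:main} applies with $d=1$. Otherwise $\theta>\Theta_1\ge C_2/M$, and it applies with $d=d_2$. In both cases $4\le R\le M/4$, so~\eqref{e:admissible} holds. The same bounds on $R$ give
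$$
r(N):=M^{-1/2}\rho\ \ge\ cM^{-1/2}M^{1-d}M^{1-md}\ \ge\ M^{-C_0},
$$
with $C_0$ depending only on $\Lambda$. By Proposition~\ref{p:count}, for large $N$ we have $\mathcal N_N(r(N))=dm^{k+1}$. Finally $m^k=(M^k)^\delta$ is comparable to $N^\delta$, which gives the lower bound in~\eqref{e:weyl}.
\end{proof}

\section{A band of eigenvalues for large alphabets}

We now prove Theorem~\ref{t:band}. Here the constants must be uniform in $m$, so we cannot argue by compactness. Instead we use that, under~\eqref{e:goodN}, the main term of $\bL$ is a multiple of a unitary operator.

Put $D=\diam S$. Let $A$ be the translate of $S$ contained in $[-D/2,D/2]$, so that $\mathcal A=a_*+\ell A$ for some $a_*$. Take $k$ from~\eqref{e:goodN} and put $R=\sqrt{mM}$. Since $D\ge m-1$, we have $\varepsilon^2M=D^2/m\ge\frac12$. Therefore
\begin{equation}\label{e:q}
\frac1{\varepsilon M}\le2\varepsilon,\qquad
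q:=\frac{D/2+R/M}R=\frac\varepsilon2+\frac1M\le0.6\,\varepsilon.
\end{equation}
In particular~\eqref{e:admissible} holds. Put $\vartheta=M\theta$. Then~\eqref{e:goodN} says that
\begin{equation}\label{e:vartheta}
\Big|\vartheta-\frac{2\pi}m\Big|\le\frac{2\pi}{m\varepsilon M}.
\end{equation}

\begin{lemm}\label{l:unitary}
There is an operator $\mathbf V$ on $\mathcal H$ which is unitary on the $m^k$-dimensional subspace of constant functions, vanishes on its orthogonal complement, and satisfies
$$
\|m^{-1/2}\bL-\mathbf V\|\le7\varepsilon.
$$
\end{lemm}

\begin{proof}
Write $v=ub$ with $u\in A^{k-1}$ and $b\in A$. By~\eqref{e:omega}, $\omega_{\alpha ub}=\omega'_{\alpha u}e^{i\vartheta\alpha b}$, where $\omega'_{\alpha u}$ is unimodular and independent of $b$. The differences of distinct points of $A$ are integers not divisible by $m$, and $S$ is a complete residue system. Hence the matrix
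$$
V_{b\alpha}=m^{-1/2}e^{2\pi i\alpha b/m},\qquad b,\alpha\in A,
$$
is unitary. Put $\psi_b(y)=(\vartheta-2\pi/m)b+\vartheta y/M$ and expand $F_w(y)=\sum_jF_{w,j}y^j$. Then~\eqref{e:bL} becomes
\begin{equation}\label{e:expand}
m^{-1/2}(\bL F)_{ub}(y)=\sum_{j,l\ge0}\Big(b+\frac yM\Big)^j\frac{(i\psi_b(y))^l}{l!}\sum_{\alpha\in A}V_{b\alpha}\,\omega'_{\alpha u}\,\alpha^lF_{\alpha u,j}.
\end{equation}
Let $\mathbf V$ be the term with $j=l=0$. It depends only on $F(0)$, and it is unitary on the constant functions.

For $|y|\le R$ we have $|b+y/M|\le qR$. By~\eqref{e:vartheta} and~\eqref{e:q},
$$
\frac D2|\psi_b(y)|\le\frac{D^2}4\cdot\frac{2\pi}{m\varepsilon M}+\frac D2\cdot\frac{2\pi(1+2\varepsilon)}m\cdot\frac RM
=\frac{\pi\varepsilon}2+\pi(1+2\varepsilon)\varepsilon\le5.1\,\varepsilon.
$$
The vector $(F_{w,j})_w$ has $\ell^2$ norm at most $R^{-j}\|F\|_R$, and $|\alpha|\le D/2$. Since $V$ is unitary, the $(j,l)$ term of~\eqref{e:expand} has operator norm at most $q^j(5.1\varepsilon)^l/l!$. Summing over $(j,l)\ne(0,0)$ gives
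$$
\|m^{-1/2}\bL-\mathbf V\|\le\frac{e^{5.1\varepsilon}}{1-0.6\,\varepsilon}-1.
$$
The right-hand side is convex in $\varepsilon$, vanishes at $0$, and is less than $0.35$ at $\varepsilon=\frac1{20}$. So it is at most $7\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:band}]
The operator $\mathbf V$ is normal. It has $m^k$ eigenvalues on the unit circle, and the rest of its spectrum is $\{0\}$. On the circles of radii $8\varepsilon$, $1-8\varepsilon$, and $1+8\varepsilon$, its resolvent therefore has norm at most $1/(8\varepsilon)$.

Put $\bL_0=\sqrt m\,\mathbf V$. By Lemma~\ref{l:unitary}, the bound~\eqref{e:neumann} holds with $\kappa=\frac78$ on the circles of radii
$$
8\varepsilon\sqrt m,\qquad (1-8\varepsilon)\sqrt m,\qquad (1+8\varepsilon)\sqrt m.
$$
So the resolvent of $\bL$ is bounded on these circles uniformly in $N$. The numbers of eigenvalues of $\bL$ outside them are $m^k$, $m^k$, and $0$ respectively. Applying Proposition~\ref{p:count} to each of the three circles gives the theorem.
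\end{proof}

\begin{thebibliography}{NSZ14}

\bibitem[AGZ10]{AGZ10} Greg Anderson, Alice Guionnet, and Ofer Zeitouni, \textit{An introduction to random matrices}, Cambridge University Press, 2010.

\bibitem[C26]{C26} Travis Cunningham, \textit{Improved fractal Weyl bounds matching improved spectral gaps for hyperbolic surfaces and open quantum maps}, arXiv:2602.20392.

\bibitem[DJ17]{DJ17} Semyon Dyatlov and Long Jin, \textit{Resonances for open quantum maps and a fractal uncertainty principle}, Comm. Math. Phys. \textbf{354}(2017), 269--316.

\bibitem[GLZ04]{GLZ04} Laurent Guillop\'e, Kevin Lin, and Maciej Zworski, \textit{The Selberg zeta function for convex co-compact Schottky groups}, Comm. Math. Phys. \textbf{245}(2004), 149--176.

\bibitem[HC57]{HC57} Harish-Chandra, \textit{Differential operators on a semisimple Lie algebra}, Amer. J. Math. \textbf{79}(1957), 87--120.

\bibitem[IZ80]{IZ80} Claude Itzykson and Jean-Bernard Zuber, \textit{The planar approximation. II}, J. Math. Phys. \textbf{21}(1980), 411--421.

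\bibitem[JN12]{JN12} Dmitry Jakobson and Fr\'ed\'eric Naud, \textit{On the critical line of convex co-compact hyperbolic surfaces}, Geom. Funct. Anal. \textbf{22}(2012), 352--368.

\bibitem[K24]{K24} Alain Kangabire, \textit{Bounds on the fractal uncertainty exponent and a spectral gap}, arXiv:2406.06815.

\bibitem[L22]{L22} Zhenhao Li, \textit{Weyl laws for open quantum maps}, J. Spectr. Theory \textbf{12}(2022).

\bibitem[LSZ03]{LSZ03} Wentao Lu, Srinivas Sridhar, and Maciej Zworski, \textit{Fractal Weyl laws for chaotic open systems}, Phys. Rev. Lett. \textbf{91}(2003), 154101.

\bibitem[M09]{M09} Elizabeth Meckes, \textit{On the approximate normality of eigenfunctions of the Laplacian}, Trans. Amer. Math. Soc. \textbf{361}(2009), 5377--5399.

\bibitem[NSZ14]{NSZ14} St\'ephane Nonnenmacher, Johannes Sj\"ostrand, and Maciej Zworski, \textit{Fractal Weyl law for open quantum chaotic maps}, Ann. of Math. \textbf{179}(2014), 179--251.

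\bibitem[NZ05]{NZ05} St\'ephane Nonnenmacher and Maciej Zworski, \textit{Fractal Weyl laws in discrete models of chaotic scattering}, J. Phys. A \textbf{38}(2005), 10683--10702.

\bibitem[NZ07]{NZ07} St\'ephane Nonnenmacher and Maciej Zworski, \textit{Distribution of resonances for open quantum maps}, Comm. Math. Phys. \textbf{269}(2007), 311--365.

\bibitem[S90]{S90} Johannes Sj\"ostrand, \textit{Geometric bounds on the density of resonances for semiclassical problems}, Duke Math. J. \textbf{60}(1990), 1--57.

\bibitem[So26]{So26} Louis Soares, \textit{Resonance counting and spectral gaps for hyperbolic surfaces via Fourier decay}, arXiv:2610.17276.

\bibitem[V91]{V91} Dan Voiculescu, \textit{Limit laws for random matrices and free products}, Invent. Math. \textbf{104}(1991), 201--220.

\bibitem[W15]{W15} Tobias Weich, \textit{Resonance chains and geometric limits on Schottky surfaces}, Comm. Math. Phys. \textbf{337}(2015), 727--765.

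\end{thebibliography}

\end{document}
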